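\documentclass[reqno,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\I{\mathrm{i}}
\def\D{{\mathbb D}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\M{{\mathcal M}}
\def\K{{\mathcal K}}
\def\On{\mathcal{O}_{\rm norm}(\overline{\mathbb D})}

\begin{document}

\title{Finiteness of phase transitions for non-univalent solutions of the Polubarinova-Galin equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solution of the Polubarinova-Galin equation with injection becomes singular when a zero of the derivative of the mapping function reaches the unit circle. Gustafsson and Lin proposed to continue it by creating a branch point at the resulting cusp. We prove that, for arbitrary analytic initial data, this has to be done only finitely many times during the entire evolution. The outcome is a global solution which is classical outside a finite set of times. It is the only solution whose free boundary is at all times a nonsingular analytic Jordan curve on its Riemann surface.

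The main tool is a monotonicity formula for the obstacle problem with weight $|f'|^2$, which classifies cusps without any bound on the number of branch points. We also give a sharp bound for the number of simultaneous cusps. It implies that a zero-free function of least Bergman norm with prescribed initial Taylor coefficients has a finitely atomic singular factor, as conjectured by Aharonov, B\'en\'eteau, Khavinson and Shapiro.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General}

This paper takes up the study by Gustafsson and Lin \cite{GL14}, \cite{GL21} of Hele-Shaw flow on a Riemann surface which is built while the fluid advances. A simply connected blob of fluid, fed by a source at the origin, is described by a map $f_t=f(\cdot,t)$ from the unit disk with $f_t(0)=0$, $f_t'(0)>0$ and
\begin{equation}\label{pg}
\re\big[\dot f(\zeta,t)\,\overline{\zeta f'(\zeta,t)}\big]=1\qquad(\zeta\in\partial\D).
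\end{equation}
This is the Polubarinova-Galin equation. Other positive source strengths amount to a change of the time variable. Some general references are \cite{Richardson}, \cite{Sakai82}, \cite{GV}. When $f'$ is allowed to have zeros in $\D$, the appropriate form of (\ref{pg}) is the L\"owner-Kufarev equation
\begin{equation}\label{lk}
\dot f=\zeta f'P,\qquad P(\zeta,t)=\frac1{2\pi}\int_0^{2\pi}\frac{e^{\I\theta}+\zeta}{e^{\I\theta}-\zeta}\,\frac{d\theta}{|f'(e^{\I\theta},t)|^2}.
\end{equation}

Both equations become singular when a zero of $f'$ reaches $\partial\D$. We call the corresponding boundary point a cusp, whatever the order of the zero. Cusps cannot be avoided, since every locally univalent solution which ceases to be univalent breaks down in finite time \cite{GL13}. The remedy proposed in \cite{GL14} is to regard a slightly larger disk as a Riemann surface over $\C$, with the current map $f_t$ as projection, and to let the fluid spread there. The cusp becomes a branch point, and the zero enters $\D$. We call this event a (phase) transition.

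The construction raises a local and a global question. The local one is whether the fluid domain stays simply connected for a short time after a transition. This was Conjecture~1.1 in \cite{GL14}, related to a difficulty met by Sakai \cite{Sakai88}, and it has been proved by Gardiner and Sj\"odin \cite{GS}.

The global question is whether transitions can go on for ever, or even accumulate at a finite time $T$. Counting zeros does not prevent this. In the simplest case, a zero which enters $\D$ leaves two new zeros just outside the circle \cite[Section~8.3]{GL14}. The question also matters for existence. In the proof of Theorem~7.1 of \cite{GL14}, the passage to a limit time uses a meromorphic continuation of $f_t$ to a fixed larger disk, but the poles of this continuation lie at the reflected zeros of $f_t'$. If infinitely many zeros have entered before time $T$, then $f_T$ is not analytic on $\overline\D$ and the local theorem cannot be applied again. We know of no earlier argument which excludes this.

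Our main result answers the global question. Call a weak solution {\bf regular} if at every time its boundary is a nonsingular analytic Jordan curve \emph{on the Riemann surface}; see Definition~\ref{def:regular}. The surface is part of the unknown.

\begin{theorem}\label{thm:main}
Let $f_0$ be analytic near $\overline\D$, with $f_0(0)=0$ and $f_0'(0)>0$.
\begin{itemize}
\item[(i)] There is exactly one regular solution $f_t$, $0\le t<\infty$, with initial value $f_0$.
\item[(ii)] There are only finitely many $t\in[0,\infty)$ for which $f_t'$ has a zero on $\partial\D$. The Riemann surface swept out by the fluid has finitely many branch points.
\item[(iii)] For all other $t>0$, $f$ is a smooth solution of (\ref{lk}), hence of (\ref{pg}).
\end{itemize}
\end{theorem}

The regular solution is the one which the construction in \cite{GL14} is designed to produce. For the cardioid, for example, it is the two-sheeted evolution in Section~8.3 there.

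The regularity theory of Caffarelli \cite{Caffarelli} and Sakai \cite{Sakai91} does not apply at an accumulation point of branch points, because the surface has no continuation past such a point. We work instead in the conformal variable of the fluid domain, where the time integral $U$ of the pressure satisfies
\[
U\ge0,\qquad \Delta U=|f'|^2
\]
near the boundary. That the subharmonicity of $|f'|^2$ can be exploited through biharmonic test functions is an idea from the theory of contractive divisors \cite{Hedenmalm}, \cite{DKSS}. Hedenmalm and Shimorin \cite{HS} used it to exclude cusps in flow from a single point on a negatively curved surface. In our situation cusps do occur. The new ingredient is a family of identities (Theorem~\ref{thm:formula}) in which this subharmonicity and the positivity of $U$ contribute with the same sign. They show that $f$ looks like a pure power near any limit of cusps, however many branch points there are nearby. Accumulating branch points would therefore approach the circle tangentially, along an almost flat part of the fluid boundary. Subordination and Hopf's lemma then show that they cannot have been created at cusps.

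\subsection{Contents of paper}

Section~\ref{sec:prep} contains the definitions, and Section~\ref{sec:local} the local existence and uniqueness theory. The monotonicity formula and its consequences are in Section~\ref{sec:formula}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:global}. In Section~\ref{sec:count} we show that, for polynomial data of degree $n$, at most $n-1$ zeros take part in a transition, and that the solution stays rational of bounded degree for all time. The application to the Bergman space is given there too.

\section{Preparatory material}\label{sec:prep}

\subsection{List of notations}

\begin{itemize}
\item $\D(a,r)$ is the open disk with center $a$ and radius $r$, and $\D=\D(0,1)$.
\item $\HH=\{z=x+\I y:y>0\}$ and $B_\rho=\HH\cap\D(0,\rho)$.
\item $m$ is area measure, $\partial=\partial/\partial z$, and $f^*(\zeta)=\overline{f(1/\bar\zeta)}$.
\item $\On$ consists of the functions analytic near $\overline\D$ with $f(0)=0$, $f'(0)>0$.
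\item $g=f'$ and $g_t=f_t'$.
\end{itemize}

\subsection{Weak and regular solutions}

Let $\M$ be a Riemann surface, $p:\M\to\C$ a nonconstant analytic function, $\tilde m=p^*m$, and $\tilde0$ a point with $p(\tilde0)=0$. The critical points of $p$ are the {\bf branch points}. As in \cite[Definition~5.1]{GL14}, an increasing family of relatively compact domains $\Omega(t)\ni\tilde0$ is a {\bf weak solution} if
\begin{equation}\label{weak}
\int_{\Omega(t)\setminus\Omega(s)}h\,d\tilde m\ge2\pi(t-s)h(\tilde0)
\end{equation}
whenever $s<t$ and $h$ is subharmonic and $\tilde m$-integrable in $\Omega(t)$.

\begin{definition}\label{def:regular}
Let $f_t\in\On$, $0\le t<T$, depend continuously on $t$ with respect to locally uniform convergence in $\D$. The family is a {\bf regular solution} if, for some $\M$, $p$, $\tilde0$ as above,
\begin{itemize}
\item[(a)] $f_t=p\circ\tilde f_t$, where $\tilde f_t$ maps a neighborhood of $\overline\D$ univalently into $\M$ and $\tilde f_t(0)=\tilde0$;
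\item[(b)] the domains $\Omega(t)=\tilde f_t(\D)$ form a weak solution.
\end{itemize}
We call $t$ a {\bf transition time} if $g_t$ has a zero on $\partial\D$, or equivalently if $\partial\Omega(t)$ contains a branch point.
\end{definition}

For domains as in (a), condition (\ref{weak}) is equivalent to the existence of a function $u_{s,t}\ge0$ on $\M$ which vanishes outside $\Omega(t)$ and satisfies
\begin{equation}\label{potential}
\Delta u_{s,t}=\chi_{\Omega(t)\setminus\Omega(s)}\tilde m-2\pi(t-s)\delta_{\tilde0}
\end{equation}
in the sense of measures; compare \cite[Section~4.2]{GL14}. Indeed, given (\ref{weak}), solve (\ref{potential}) in $\Omega(t)$ with zero boundary values. Testing with Green's functions shows that $u_{s,t}\ge0$, and testing with harmonic functions shows that its normal derivative vanishes. The converse follows from Green's formula if $h$ is subharmonic near $\overline{\Omega(t)}$, and in general by dilation in the variable $\zeta$.

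The function $u_{s,t}$ is $C^1$ outside $\tilde0$, so its gradient vanishes at its zeros. It is positive and superharmonic in $\Omega(s)$, hence positive on $\overline{\Omega(s)}$ by Hopf's lemma. Thus
\begin{equation}\label{strict}
\overline{\Omega(s)}\subset\Omega(t)\qquad(s<t).
\end{equation}
The maps $\varphi_{s,t}=\tilde f_t^{-1}\circ\tilde f_s$ satisfy $f_s=f_t\circ\varphi_{s,t}$ and $|\varphi_{s,t}(\zeta)|\le|\zeta|$. For $h$ harmonic in $\D$ and integrable with respect to $|g_t|^2m$, (\ref{weak}) gives
\begin{equation}\label{qi}
\int_\D h|g_t|^2dm=\int_\D(h\circ\varphi_{s,t})|g_s|^2dm+2\pi(t-s)h(0).
\end{equation}

For $0\le a<b<T$ put
\[
r=r(a,b)=\max_{\overline\D}|\varphi_{a,b}|<1.
\]
Then $|\varphi_{a,t}|\le r$ for all $t\ge b$. For these $t$, the function $U_t=u_{0,t}\circ\tilde f_t$ satisfies
\begin{equation}\label{annulus}
0\le U_t\le t\log\frac1{|\zeta|},\qquad\Delta U_t=|g_t|^2\qquad(r<|\zeta|<1).
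\end{equation}
So $\overline{f_t}g_t-4\partial U_t$ is analytic in this annulus, with boundary values $f_t^*g_t$ on $\partial\D$. Therefore
\begin{equation}\label{reflect}
4\partial U_t=g_t\,(\overline{f_t}-f_t^*)
\end{equation}
near $\partial\D$, and this formula continues $f_t$ meromorphically to $\D(0,1/r)$.

\section{Local theory of regular solutions}\label{sec:local}

\subsection{Continuation past a cusp}

The star-shapedness in the next proposition is the theorem of Gardiner and Sj\"odin \cite{GS}. We give a proof because we also need the absence of cusps. It follows the maximum principle approach suggested in \cite[Section~7]{GL14}, with a family of vector fields in place of the radial one.

\begin{proposition}\label{prop:local}
Let $f\in\On$. For some $\rho>1$ and $\varepsilon>0$ there is a regular solution on $[0,\varepsilon)$ with $f_0=f$, $\M=\D(0,\rho)$ and $p=f$, which has no transition time in $(0,\varepsilon)$. Its domains $D(t)$ are star-shaped and decrease to $\overline\D$ as $t\downarrow0$. Every regular solution with initial value $f$ has $\Omega(t)=\tilde f_0(D(t))$, and agrees with this one, for small $t$.
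\end{proposition}

\begin{proof}
Choose $\rho>1$ so that $g$ is analytic near $\overline{\D(0,\rho)}$ and has no zeros in $1<|z|\le\rho$. Let $\lambda$ equal $0$ in $\D$, $|g|^2$ in $1\le|z|<\rho$, and $1$ elsewhere. Let $u=u_t$ be the smallest nonnegative function with $\Delta u\le\lambda-2\pi t\delta_0$. By the theory of partial balayage (\cite{GSakai}, \cite[Section~4.2]{GL14}), $u$ increases with $t$, is $C^1$ outside the origin, and satisfies
\[
\Delta u=\lambda\chi_{D(t)}-2\pi t\delta_0,\qquad D(t)=\{u>0\}\qquad(t>0).
\]
Put $D(0)=\D$. As in (\ref{strict}), $\overline\D\subset D(t)$ for $t>0$.

Given $1<\rho'<\rho$, a competitor for small $t$ is the radial potential obtained by spreading the mass $2\pi t$ uniformly over $(1+\rho')/2<|z|<\rho'$. Hence $u\le t\log^+(\rho'/|z|)$. Also $u\ge t\log(1/|z|)$ in $\D$. So $D(t)$ decreases to $\overline\D$, and the harmonic function $u/t+\log|z|$ tends to zero uniformly in $\D$ as $t\downarrow0$.

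Let $\Pi$ be the monic polynomial whose roots are the zeros of $g$ on $\partial\D$, and put
\[
X(z)=z(1+c\,\Pi(z)),\qquad c\in\C,\quad|c|\le c_0.
\]
Here $c_0>0$ is so small that $|c\,\Pi|\le1/2$ in $\D(0,\rho)$. In $1<|z|<\rho$ the function $\Pi g'/g$ is bounded. Moreover $\re(zg'/g)$ is bounded below there, since $\re\frac z{z-\omega}>0$ when $|\omega|=1<|z|$. Thus
\[
2\re(X'+Xg'/g)\ge-K\qquad(1<|z|<\rho),
\]
with $K>0$ independent of $c$. Set
\[
v=2\re(X\partial u)+Ku.
\]
As distributions in $D(t)\setminus\{0\}$ we have $\Delta v=2\re\partial(X\lambda)+K\lambda$, that is,
\[
\Delta v=\lambda\big(2\re(X'+Xg'/g)+K\big)+|g|^2\re(1+c\,\Pi)\,d\theta|_{\partial\D}\ \ge0.
\]
On $\partial D(t)$, $v=0$. Fix $r_0<1$ with $K\log(1/r_0)<1/2$. On $|z|=r_0$,
\[
v/t\to-\re(1+c\,\Pi)+K\log(1/r_0)<0\qquad(t\downarrow0),
\]
uniformly in $z$ and $c$. By the maximum principle there is $\varepsilon>0$ such that, for $0<t<\varepsilon$ and all $|c|\le c_0$, the derivative $2\re(X\partial u)$ of $u$ along $X$ is nonpositive in $|z|>r_0$.

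The choice $c=0$ shows that $D(t)$ is star-shaped. If $z_0\in\partial D(t)$, then $|z_0|>1$ and $\Pi(z_0)\ne0$. For $z$ near $z_0$ the vectors $X(z)$ therefore cover a fixed disk around $z_0$ as $c$ varies. So $u$ is monotone near $z_0$ in an open cone of directions, and $D(t)$ is a Lipschitz Jordan domain.

Let $\tilde f_t:\D\to D(t)$ be the normalized conformal map and $f_t=f\circ\tilde f_t$. The function $\bar f-4\partial u/g$ is analytic in $D(t)\setminus\overline\D$ and has boundary values $\bar f$ on $\partial D(t)$. By reflection, $f_t$ extends analytically across $\partial\D$. So does $\tilde f_t$, because $g\ne0$ on $\partial D(t)$. The exterior cones exclude zeros of $\tilde f_t'$ on $\partial\D$. This proves (a), and also that $g_t\ne0$ on $\partial\D$. Property (b) holds with $u_{s,t}=u_t-u_s$.

Since $0\le u_t-u_s\le(t-s)\log^+(\rho/|z|)$, we have $D(t)=\bigcup_{s<t}D(s)$. The interior of $\bigcap_{t>s}D(t)$ differs from the Jordan domain $D(s)$ by a null set, hence equals it. Continuity in $t$ now follows from Carath\'eodory's kernel theorem.

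Finally, take any regular solution with initial value $f$. For small $t$ we can transplant $u_t$ to its surface by $\tilde f_0$. Both this function and $u_{0,t}$ have compact support and satisfy $\Delta u\le\chi_{\M\setminus\Omega(0)}\tilde m-2\pi t\delta_{\tilde0}$, with equality where they are positive. The modulus of their difference is thus subharmonic with compact support on a noncompact surface, so it vanishes. The Jordan domains $\Omega(t)$ and $\tilde f_0(D(t))$ then agree up to a null set, and so coincide.
\end{proof}

\begin{corollary}\label{cor:unique}
Two regular solutions with the same initial value agree as long as both are defined. For a regular solution, every point of $\Omega(t)\setminus\overline{\Omega(a)}$ lies on $\partial\Omega(s)$ for some $s\in(a,t)$.
\end{corollary}

\begin{proof}
The set of times at which two solutions agree is closed by continuity, and open to the right by Proposition~\ref{prop:local}. For the second statement, let $z$ be the point and $s=\inf\{\tau:z\in\Omega(\tau)\}$. Proposition~\ref{prop:local}, applied at time $s$, gives $z\in\overline{\Omega(s)}$, so $s>a$. As $\tau\uparrow s$ we have $\varphi_{\tau,s}'(0)\to1$, hence $\varphi_{\tau,s}\to{\rm id}$ and $\Omega(s)=\bigcup_{\tau<s}\Omega(\tau)$. Thus $z\notin\Omega(s)$.
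\end{proof}

\subsection{The solution between transitions}

\begin{lemma}\label{lem:between}
Let $f_t$ be a regular solution on $[0,T)$, $T<\infty$, with no transition time in $[a,T)$. Let $a<b<T$ and $r=r(a,b)$. Then the $f_t$, $b\le t<T$, are analytic and locally uniformly bounded in $\D(0,1/r)$. Moreover, $f$ is a smooth solution of (\ref{lk}) for $a<t<T$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:unique}, $g_t$ has no zeros in the annulus $r<|\zeta|<1$. By (\ref{qi}) the $g_t$ are bounded in $L^2(\D)$, and $g_t(0)\ge g_0(0)$. Hurwitz' theorem shows that the $1/g_t$ are locally uniformly bounded in the annulus. So are the $\partial U_t$, by (\ref{annulus}). The first assertion now follows from (\ref{reflect}) and the maximum principle. By Vitali's theorem, $f_t$ is continuous in $t$ throughout $\D(0,1/r)$.

Let $s<t$ both tend to $\tau\in(b,T)$. Then $\varphi=\varphi_{s,t}\to{\rm id}$ in $\D$. The convergence holds in $C^1(\overline\D)$, since $f_s=f_t\circ\varphi$ and $g_\tau\ne0$ near $\partial\D$. Put $\ell(\theta)=-\log|\varphi(e^{\I\theta})|>0$. For harmonic polynomials $h$, (\ref{qi}) gives
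\[
(t-s)\int_0^{2\pi}h\,d\theta=\int_{\D\setminus\varphi(\D)}h|g_t|^2dm=\int_0^{2\pi}\big(h|g_\tau|^2+o(1)\big)\ell\,d\theta.
\]
Taking first $h=1$, we see that the measures $\ell\,d\theta/(t-s)$ are bounded, and then that they converge weakly to $|g_\tau|^{-2}d\theta$. By Schwarz' formula, $(t-s)^{-1}\log(\varphi(\zeta)/\zeta)\to-P(\zeta,\tau)$. Together with $f_t-f_s=f_t-f_t\circ\varphi$ this gives (\ref{lk}) in $\D$.

On $\partial\D$ we have $\re P=1/(g_tg_t^*)$. So for $t$ near $\tau$ the right member of (\ref{lk}) is analytic, and continuous in $t$, in a fixed neighborhood of $\overline\D$. The equation then holds there, and repeated differentiation gives smoothness in $t$. Since $b$ was arbitrary, the lemma follows.
\end{proof}

\section{A monotonicity formula}\label{sec:formula}

\subsection{Preliminaries and statement}

Time plays no role in this section. For $0<R\le\infty$, let $\K(R)$ be the class of pairs $(F,U)$ such that $F$ is analytic in $B_R$,
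\[
U\ge0\quad\text{and}\quad\Delta U=|F'|^2\quad\text{in }B_R,
\]
and $U$ vanishes continuously on $(-R,R)$. Nothing is assumed about the zeros of $F'$. We write
\[
M(\rho)=\sup_{B_\rho}U\qquad(0<\rho<R).
\]
Since $U$ is real analytic, $M(\rho)>0$ unless $U\equiv0$.

\begin{lemma}\label{lem:compact}
There is an absolute constant $C$ such that, if $(F,U)\in\K(R)$, $2\rho<R$ and $z,w\in B_\rho$, then
\[
|\nabla U(z)|\le\frac{CM(2\rho)}\rho,\quad|F'(z)|^2\le\frac{CM(2\rho)}{\rho\,\im z},\quad|F(z)-F(w)|^2\le CM(2\rho)\frac{|z-w|}\rho.
\]
\end{lemma}

\begin{proof}
We may take $\rho=1$ and $M(2)=1$. Comparison with the harmonic measure of the semicircle $|z|=2$ gives $U\le Cy$ in $B_{3/2}$. Let $z=x+\I y\in B_1$. Testing $\Delta U$ against a cutoff function in $\D(z,y/2)$ gives $\int_{\D(z,y/4)}|F'|^2dm\le Cy$. Hence $|F'|^2\le C/y$ in $\D(z,y/8)$. The gradient estimate for Poisson's equation in this disk gives $|\nabla U(z)|\le C$. The last inequality follows on integrating $|F'|\le Cy^{-1/2}$.
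\end{proof}

Thus $F$ extends continuously to the diameter. If $M(2\rho)$ and $F(0)$ stay bounded along a sequence of pairs, then a subsequence converges uniformly on $\overline{B_\rho}$ to a pair in $\K(\rho)$.

Fix $k>2$ and put $L=2\pi/k<\pi$. Let $A(\theta)=(1-\cos k\theta)/k$ on $[0,L]$ and $A=0$ elsewhere. For $0\le\theta\le\pi$ define
\[
\Psi(\theta)=\int_{\theta-(\pi-L)}^\theta A(\vartheta)\,d\vartheta,\qquad H=\Psi''.
\]
Then $\Psi>0$ on $(0,\pi)$, $\Psi$ vanishes to third order at both end points, and
\[
H(\theta)=\chi_{[0,L]}(\theta)\sin k\theta+\chi_{[0,L]}(\pi-\theta)\sin k(\pi-\theta).
\]
Also $\Psi\le2\pi/k^2$, with equality if $L\le\theta\le\pi-L$.

We use the coordinates $z=e^\xi$, $\xi=s+\I\theta$, and set
\[
v(s,\theta)=e^{-ks}U(e^\xi),\qquad G(\xi)=e^{(1-k/2)\xi}F'(e^\xi).
\]
For a smooth function $\eta(s)\ge0$ put
\begin{align*}
D_k(\eta)&=4\iint\eta\,\Psi\,|G'|^2\,ds\,d\theta+k\int\eta\,\big(v(s,L)+v(s,\pi-L)\big)\,ds,\\
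E_k(\eta)&=\iint\big(\eta''\,\Psi\,|G|^2+(\eta''-2k\eta')\,Hv\big)\,ds\,d\theta.
\end{align*}
Note that $D_k(\eta)\ge0$, and that $E_k(\eta)$ involves only derivatives of $\eta$.

\begin{theorem}\label{thm:formula}
Let $(F,U)\in\K(R)$ and $k>2$. If $\eta$ has compact support in $(-\infty,\log R)$, then
\begin{equation}\label{formula}
E_k(\eta)=D_k(\eta).
\end{equation}
We may also allow $\eta=1$ near $-\infty$ if $M(\rho)=o(\rho^k)$ as $\rho\to0$. We may allow $\eta=1$ near $+\infty$ if $R=\infty$ and $M(\rho)=o(\rho^k)$ as $\rho\to\infty$.
\end{theorem}

In particular, if $\eta$ is a smooth decreasing step function, then $E_k(\eta)$ increases as the step is moved to the right.

\begin{proof}
The equation for $U$ becomes
\[
v_{ss}+2kv_s+k^2v+v_{\theta\theta}=|G|^2.
\]
So $V(\theta)=\int\eta v\,ds$ satisfies
\[
V''+k^2V=\int\big(\eta|G|^2-(\eta''-2k\eta')v\big)ds.
\]
By Lemma~\ref{lem:compact}, $V$ is Lipschitz on $[0,\pi]$, and $V(0)=V(\pi)=0$. Integration by parts gives $\int_0^L(V''+k^2V)\sin k\theta\,d\theta=-kV(L)$, and similarly at the other end. Hence
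\begin{equation}\label{first}
\iint\eta H|G|^2+k\big(V(L)+V(\pi-L)\big)=\iint(\eta''-2k\eta')Hv.
\end{equation}
On the other hand $\Delta|G|^2=4|G'|^2$, so Green's formula gives
\begin{equation}\label{second}
4\iint\eta\Psi|G'|^2=\iint(\eta''\Psi+\eta H)|G|^2.
\end{equation}
There are no boundary terms. Indeed, near $\theta=0$ we have $|G|^2=O(\theta^{-1})$ and $\nabla|G|^2=O(\theta^{-2})$ by Lemma~\ref{lem:compact} and Cauchy's estimate, while $\Psi=O(\theta^3)$ and $\Psi'=O(\theta^2)$. The same applies near $\theta=\pi$. Adding (\ref{first}) and (\ref{second}) proves (\ref{formula}).

By Lemma~\ref{lem:compact}, cutting off $\eta$ over the interval $[\log\rho-1,\log\rho]$ contributes $O(M(2\rho)\rho^{-k})$ to $E_k$. The remaining assertions follow by monotone convergence.
\end{proof}

\subsection{Rigidity and blow-up}

For $\alpha\in\C\setminus\{0\}$ and an integer $\nu\ge2$, the pair
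\begin{equation}\label{model}
F(z)=\alpha z^\nu,\qquad U(z)=\tfrac12|\alpha|^2(\im z^\nu)^2
\end{equation}
belongs to $\K(\infty)$. We show that these are the only blow-ups at a cusp. The scheme of passing from a monotonicity formula to a classification of blow-ups is familiar from the classical obstacle problem \cite{Weiss}, and Lemma~\ref{lem:three} is of the type used in \cite{Simon}.

\begin{theorem}\label{thm:liouville}
Let $(F,U)\in\K(\infty)$, $U\not\equiv0$, $F(0)=0$ and $k>2$. Assume that for every $\varepsilon>0$
\[
M(\rho)=O(\rho^{k-\varepsilon})\quad(\rho\to0),\qquad M(\rho)=O(\rho^{k+\varepsilon})\quad(\rho\to\infty).
\]
Then $k=2\nu$ is an even integer, and $(F,U)$ has the form (\ref{model}).
\end{theorem}

\begin{proof}
Let $0\le\eta\le1$, with $\eta=1$ near $-\infty$ and $\eta=0$ near $+\infty$. For $2<k'<k$ we have $D_{k'}(\eta)=E_{k'}(\eta)$. For $k'>k$ we have $D_{k'}(1-\eta)=-E_{k'}(\eta)$. Since $\eta'$ has compact support, $E_{k'}(\eta)$ is continuous in $k'$. Fatou's lemma therefore gives
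\[
D_k(\eta)+D_k(1-\eta)\le E_k(\eta)-E_k(\eta)=0.
\]
So $G$ is a constant $\gamma$, and $U=0$ on the ray $\theta=L$. As $U\ge0$, also $\nabla U=0$ there. The function
\[
U-|\gamma|^2k^{-2}|z|^k(1-\cos k\theta)
\]
is harmonic in $\HH$ with zero Cauchy data on this ray, so it vanishes. Hence $\gamma\ne0$, and the boundary condition at $\theta=\pi$ gives $\cos k\pi=1$. This is (\ref{model}) with $\nu=k/2$ and $\alpha=\gamma/\nu$.
\end{proof}

\begin{example}
The sign of $U$ is essential. The function
\[
F(z)=z^2-\frac{8\I}3z+\frac{8\I}{3(z+\I)}-\frac83
\]
has $F'(0)=F'(\I)=0$, so it has a cusp and a branch point. The equation $4\partial U=F'(z)(\overline{F(z)}-\overline{F(\bar z)})$ has a smooth real solution in $\HH$ with zero Cauchy data on the real axis. It satisfies $\Delta U=|F'|^2$ and $|U|\le C|z|^4$. By Theorem~\ref{thm:liouville} it must take negative values.
\end{example}

Call $k$ {\bf admissible} if $k>2$ and $k$ is not an even integer.

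\begin{lemma}\label{lem:three}
For each admissible $k$ there is a constant $C_k$ such that, for all $(F,U)\in\K(R)$ and $0<\rho_1\le\rho\le\rho_2<R$,
\begin{equation}\label{three}
\frac{M(\rho)}{\rho^k}\le C_k\max\Big\{\frac{M(\rho_1)}{\rho_1^k},\frac{M(\rho_2)}{\rho_2^k}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of pairs and radii for which the ratio of the left member to the maximum tends to infinity. We may assume that $\rho$ maximizes $M(\rho)\rho^{-k}$ on $[\rho_1,\rho_2]$, and normalize so that $\rho=1$, $M(1)=1$, $F(0)=0$. Then $M(\sigma)\le\sigma^k$ for $\rho_1\le\sigma\le\rho_2$, and $M(\rho_1)\to0$. Since $M(\rho_2)\ge1$, we have $\rho_2\to\infty$. By Lemma~\ref{lem:compact}, a subsequence converges to a pair in $\K(\infty)$ with $M(1)=1$ and $M(\sigma)\le\sigma^k$ for all $\sigma>0$. This contradicts Theorem~\ref{thm:liouville}.
\end{proof}

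We use (\ref{three}) in two ways. If $M(\rho)=o(\rho^k)$ as $\rho\to0$, then letting $\rho_1\to0$ gives
\begin{equation}\label{decay}
M(\rho)\le C_k(\rho/\rho_2)^kM(\rho_2)\qquad(0<\rho\le\rho_2<R).
\end{equation}
Suppose on the other hand that, for some $\rho_0<\rho_2$,
\begin{equation}\label{start}
M(\rho_0)\rho_0^{-k}>C_kM(\rho_2)\rho_2^{-k}.
\end{equation}
Then (\ref{three}) with $\rho=\rho_0$ shows that the first entry of the maximum is the larger one whenever $\rho_1\le\rho_0$. Hence
\begin{equation}\label{doubling}
M(\rho)\le C_k(\rho/\rho_1)^kM(\rho_1)\qquad(0<\rho_1\le\rho\le\rho_0).
\end{equation}

\begin{theorem}\label{thm:blowup}
Let $(F,U)\in\K(R)$, $U\not\equiv0$.
\begin{itemize}
\item[(i)] For all large $k$, $M(\rho)\rho^{-k}$ is unbounded as $\rho\to0$.
\item[(ii)] If $M(\rho)=O(\rho^3)$, then every sequence $\rho_j\to0$ has a subsequence along which
\[
\Big(\frac{F(\rho_jz)-F(0)}{\sqrt{M(\rho_j)}},\ \frac{U(\rho_jz)}{M(\rho_j)}\Big)
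\]
converges, uniformly on bounded subsets of $\overline\HH$, to a pair of the form (\ref{model}).
\end{itemize}
\end{theorem}

\begin{proof}
If (i) fails, then $M(\rho)=o(\rho^k)$ for every $k$. By Hopf's lemma $U$ is not harmonic, so $F'\not\equiv0$. Fix $\rho<R$ and a step function $\eta$ which equals $1$ for $s\le\log\rho$ and vanishes near $\log R$. Then $E_k(\eta)\le Ck\rho^{-k}$, with $C$ independent of $k$. Take a closed disk in $B_{\rho/2}$ on which $F'\ne0$. On this disk we have, for large $k$, $\Psi=2\pi/k^2$ and
\[
|G'|^2=|z|^{2-k}\,\big|(1-k/2)F'+zF''\big|^2\ge ck^2(\rho/2)^{-k}.
\]
So $D_k(\eta)\ge c'(\rho/2)^{-k}$, which contradicts (\ref{formula}) as $k\to\infty$.

For (ii), let $\kappa$ be the supremum of all $k$ with $M(\rho)=O(\rho^k)$. Then $3\le\kappa<\infty$. For admissible $k<\kappa$, (\ref{decay}) gives
\[
M(\rho\rho_j)\le C_k\rho^kM(\rho_j)\qquad(\rho\le1).
\]
For admissible $k>\kappa$, (\ref{start}) holds for some $\rho_0$, and (\ref{doubling}) gives the same inequality for $1\le\rho\le\rho_0/\rho_j$. So a subsequence of the rescaled pairs converges. The limit has $M(1)=1$ and satisfies the hypotheses of Theorem~\ref{thm:liouville} with exponent $\kappa$.
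\end{proof}

\section{Global regular solutions}\label{sec:global}

Consider a regular solution on $[0,T)$ with $T<\infty$. We may replace $\M$ by $\bigcup_{t<T}\Omega(t)$. This surface is simply connected, and $p$ is a nonconstant analytic function on it with finite Dirichlet integral. So we may take
\begin{equation}\label{uniform}
\M=\D,\qquad\tilde0=0,\qquad p'(0)>0.
\end{equation}
By the kernel theorem, $\tilde f_t\to{\rm id}$ and $f_t\to p$ locally uniformly in $\D$ as $t\uparrow T$.

For the proof of Theorem~\ref{thm:main} we need two results. The first is the main step.

\begin{proposition}\label{prop:finite}
A regular solution on $[0,T)$, $T<\infty$, has finitely many transition times.
\end{proposition}

\begin{proof}
Each $\overline{\Omega(t)}$ contains finitely many branch points, and the curves $\partial\Omega(t)$ are disjoint. So if the assertion fails, there are $t_j\uparrow T$ and $\zeta_j\in\partial\D$ with $g_{t_j}(\zeta_j)=0$. We may assume that $t_j>T/2$ and $\zeta_j\to\zeta_0$. We pass to further subsequences without comment.

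{\it Step 1: the limit pair.} For $z\in\HH$ put
\[
F_j(z)=f_{t_j}(\zeta_je^{\I z}),\qquad U_j(z)=U_{t_j}(\zeta_je^{\I z}),\qquad F(z)=p(\zeta_0e^{\I z}).
\]
Define $\phi_j:\overline\HH\to\HH$ by $\zeta_0e^{\I\phi_j(z)}=\tilde f_{t_j}(\zeta_je^{\I z})$, choosing the branch of the logarithm so that $\phi_j\to{\rm id}$ locally uniformly in $\HH$. Then
\begin{equation}\label{subord}
F_j=F\circ\phi_j.
\end{equation}
Since $F_j'(0)=0$ and $\phi_j'(0)\ne0$, the point $\omega_j=\phi_j(0)\in\HH$ is a zero of $F'$.

Let $r=r(0,T/2)$ and $R=\frac13\log(1/r)$. By (\ref{annulus}), $(F_j,U_j)\in\K(3R)$ and $U_j\le Ty$. Also $F_j\to F$ in $\HH$. By Lemma~\ref{lem:compact}, $(F_j,U_j)$ converges uniformly on $\overline{B_R}$ to a pair $(F,U)\in\K(R)$. As $F$ is nonconstant, $U\not\equiv0$. Let $M_j(\rho)$ and $M(\rho)$ be the suprema of $U_j$ and $U$ over $B_\rho$.

Because $g_{t_j}(\zeta_j)=0$, (\ref{reflect}) shows that $\nabla U_j=O(|z|^3)$, so $M_j(\rho)=O(\rho^4)$ for each $j$. By (\ref{decay}),
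\begin{equation}\label{decayj}
M_j(\rho)\le C_3(\rho/\rho_2)^3M_j(\rho_2)\qquad(0<\rho\le\rho_2<R).
\end{equation}
In the limit $M(\rho)=O(\rho^3)$, so both parts of Theorem~\ref{thm:blowup} apply to $(F,U)$. By part (i), the strict inequality (\ref{start}) holds for $M$ with some admissible $k$ and some $\rho_0<\rho_2<R$. It then holds for $M_j$ when $j$ is large, and therefore
\begin{equation}\label{doublingj}
M_j(\rho)\le C_k(\rho/\rho_1)^kM_j(\rho_1)\qquad(0<\rho_1\le\rho\le\rho_0).
\end{equation}

{\it Step 2: $\omega_j\to0$.} By Theorem~\ref{thm:blowup}(ii), for every small $\rho>0$ there is $\delta>0$ such that $|F-F(0)|\ge\delta$ on the semicircle $|z|=\rho$. Choose $0<y<\rho$ with $|F-F(0)|<\delta/2$ on the segment $[0,\I y]$. For large $j$ we have $|F_j-F(0)|<\delta$ on this segment. By (\ref{subord}), the curve $\phi_j([0,\I y])$ then avoids the semicircle. One of its end points tends to $\I y\in B_\rho$, so the other one, $\omega_j$, also lies in $B_\rho$.

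{\it Step 3: blow-up at time $T$.} Put $\rho_j=|\omega_j|$ and $\lambda_j=M(\rho_j)$. By Theorem~\ref{thm:blowup}(ii),
\begin{equation}\label{hat}
\hat F_j(w):=\frac{F(\rho_jw)-F(0)}{\sqrt{\lambda_j}}\to\alpha w^\nu\qquad(\alpha\ne0),
\end{equation}
uniformly on bounded subsets of $\overline\HH$. We may assume that $\omega_j/\rho_j\to w_0$, where $|w_0|=1$. The points $\omega_j/\rho_j$ are zeros of $\hat F_j'$, while $\alpha w^\nu$ has no critical point in $\HH$. Hence $w_0=\pm1$.

{\it Step 4: blow-up at the times $t_j$.} We have $\lambda_j\to0$, and $M_j(\rho)\to M(\rho)>0$ for fixed $\rho$. So there are $\sigma_j\to0$ with $M_j(\sigma_j)=\lambda_j$. Put
\[
\check F_j(z)=\frac{F_j(\sigma_jz)-F(0)}{\sqrt{\lambda_j}},\qquad\check U_j(z)=\frac{U_j(\sigma_jz)}{\lambda_j},\qquad\psi_j(z)=\frac{\phi_j(\sigma_jz)}{\rho_j}.
\]
Then $\check F_j=\hat F_j\circ\psi_j$, $\psi_j(0)\to w_0$ and $\check F_j(0)\to\alpha w_0^\nu$. By (\ref{doublingj}) and Lemma~\ref{lem:compact}, $(\check F_j,\check U_j)$ converges uniformly on bounded sets to a pair $(\check F,\check U)\in\K(\infty)$ with $\sup_{B_1}\check U=1$. By (\ref{decayj}) and Lemma~\ref{lem:compact},
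\begin{equation}\label{flat}
\check U(z)=O(|z|^3),\qquad\check F(z)=\alpha w_0^\nu+O(|z|^{3/2})\qquad(z\to0).
\end{equation}
By Hopf's lemma $\check U$ is not harmonic. Thus $\check F$ is nonconstant.

Choose $K>1$ with $|\alpha|K^\nu>\max_{\overline{B_1}}|\check F|$. By (\ref{hat}), the connected set $\psi_j(\overline{B_1})$ avoids the semicircle $|w|=K$ for large $j$. It contains $\psi_j(0)$, so it lies in $B_K$. Using (\ref{hat}) again, we get $\psi_j^\nu\to\check F/\alpha$ uniformly on $\overline{B_1}$.

On a small half-disk $\overline{B_\delta}$ we therefore have $|\psi_j^\nu-w_0^\nu|<1/2$ for large $j$. Since $\psi_j(0)\to w_0$, the $\psi_j$ converge there to the branch $\psi$ of $(\check F/\alpha)^{1/\nu}$ with $\psi(0)=w_0$. Now $\im\psi$ is harmonic and nonnegative in $B_\delta$. As $w_0$ is real, (\ref{flat}) gives $\im\psi=O(|z|^{3/2})$. By Hopf's lemma $\im\psi\equiv0$. So $\psi$ and $\check F$ are constant, a contradiction.
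\end{proof}

The second result excludes late transitions. Its proof is the argument by which boundary zeros of contractive divisors are excluded in \cite{Hedenmalm}.

\begin{lemma}\label{lem:late}
Let $f_t$ be a regular solution on $[0,\infty)$ and $r=r(0,1)$. Every transition time $t\ge1$ satisfies
\[
2\pi t\le\frac3{(1-r)^2}\int_\D|g_0|^2dm.
\]
\end{lemma}

\begin{proof}
Let $g_t(\omega)=0$, $|\omega|=1$, and put
\[
\Gamma(\zeta)=\frac{(1-|\zeta|^2)^2}{|\omega-\zeta|^2},\qquad h(\zeta)=\re\frac2{(1-\bar\omega\zeta)^2}-1.
\]
Then $\Delta\Gamma=-4h$, and $\Gamma$ and $\nabla\Gamma$ vanish on $\partial\D\setminus\{\omega\}$. Near $\omega$ we have $\Gamma=O(1)$, $\nabla\Gamma=O(|\zeta-\omega|^{-1})$ and $g_t=O(|\zeta-\omega|)$. So Green's formula gives
\[
\int_\D h|g_t|^2dm=-\int_\D\Gamma|g_t'|^2dm\le0.
\]
Now apply (\ref{qi}) with $s=0$, using $h(0)=1$ and $|h\circ\varphi_{0,t}|\le3(1-r)^{-2}$.
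\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Uniqueness is contained in Corollary~\ref{cor:unique}. By Proposition~\ref{prop:local} there is a regular solution for a short time. Let $[0,T)$ be the union of all intervals of existence. The solutions on these intervals fit together to a regular solution on $[0,T)$. Its surface is obtained by gluing copies of $\D$ by the maps $\varphi_{s,t}$, which are determined by $f_s$ and $f_t$, as in \cite[Lemma~3.1]{GL14}.

Suppose that $T<\infty$, and normalize as in (\ref{uniform}). By Proposition~\ref{prop:finite}, some interval $[a,T)$ is free from transitions. Lemma~\ref{lem:between} then shows that $p=\lim_{t\uparrow T}f_t$ belongs to $\On$. Apply Proposition~\ref{prop:local} to $p$, enlarge $\M$ to $\D(0,\rho)$, and set $\Omega(T+t)=D(t)$ for $0\le t<\varepsilon$. As $t\uparrow T$, the potentials $u_{s,t}$ increase to a function $u_{s,T}\le T\log^+(1/|z|)$ which satisfies (\ref{potential}). For $s<T<t$ we take $u_{s,t}=u_{s,T}+u_{T,t}$. This gives a regular solution on $[0,T+\varepsilon)$, a contradiction. Hence $T=\infty$, which proves (i).

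By Proposition~\ref{prop:finite} and Lemma~\ref{lem:late} there are finitely many transition times. By Corollary~\ref{cor:unique}, all branch points of $\bigcup_t\Omega(t)$ lie in $\overline{\Omega(0)}$ or on the corresponding finitely many curves $\partial\Omega(t)$. This proves (ii), and (iii) follows from Lemma~\ref{lem:between}.
\end{proof}

\section{The number of simultaneous cusps}\label{sec:count}

\subsection{Polynomial initial data}

The argument of Lemma~\ref{lem:late} has a version for several boundary points.

\begin{theorem}\label{thm:count}
Let $g\not\equiv0$ be analytic and square integrable in $\D$, let $n\ge1$, and assume that
\begin{equation}\label{moments}
\int_\D\zeta^k|g|^2dm=0\qquad(k\ge n).
\end{equation}
Let $\zeta_1,\dots,\zeta_l\in\partial\D$ be distinct, and let $d_1,\dots,d_l$ be positive integers with
\begin{equation}\label{vanish}
\int_{\D\cap\D(\zeta_j,\varepsilon)}|g|^2dm=o(\varepsilon^{2d_j})\qquad(\varepsilon\to0).
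\end{equation}
Then $d_1+\dots+d_l\le n-1$.
\end{theorem}

\begin{proof}
Suppose that $\sum d_j\ge n$, and put
\[
h(\zeta)=\prod_j\Big(\frac{-\zeta_j\zeta}{(\zeta-\zeta_j)^2}\Big)^{d_j},\qquad\kappa(\zeta)=\frac{\zeta h'(\zeta)}{h(\zeta)}=\sum_jd_j\frac{\zeta_j+\zeta}{\zeta_j-\zeta}.
\]
Then $h>0$ on $\partial\D\setminus\{\zeta_j\}$. Also $\re\kappa>0$ in $\D$, so $\kappa$ has no zeros in $\D$ and only simple zeros on $\partial\D$. The functions
\[
\Phi=1-\cos(\arg h),\qquad w=|h|\,|\zeta g/\kappa|^2
\]
satisfy $w\Delta\Phi=|g|^2\re h$. Locally in $\D\setminus\{0\}$, $w$ is the squared modulus of an analytic function, so $\Delta w\ge0$.

Let $0\le\eta_\varepsilon\le1$ be a smooth cutoff function which vanishes within distance $\varepsilon$ of the $\zeta_j$, equals $1$ beyond distance $2\varepsilon$, and has first and second derivatives $O(\varepsilon^{-1})$ and $O(\varepsilon^{-2})$. We claim that, for small $\varepsilon$,
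\begin{equation}\label{green}
\int_\D\eta_\varepsilon\Phi\,\Delta w\,dm\le\int_\D w\,\Delta(\eta_\varepsilon\Phi)\,dm.
\end{equation}
If $g$ is analytic near $\overline\D$, Green's formula gives equality. Indeed, $\Phi$ and $\nabla\Phi$ vanish on $\partial\D\setminus\{\zeta_j\}$. At a zero $\omega$ of $\kappa$ we have $\Phi=O(|\zeta-\omega|^4)$ and $w=O(|\zeta-\omega|^{-2})$. At the origin $\Phi=O(1)$ and $w=O(|\zeta|^3)$. The gradients obey the corresponding bounds, so these points do not contribute. For general $g$, apply this to $g(\rho\zeta)$ and let $\rho\uparrow1$. The right member converges, being the integral of $|g(\rho\zeta)|^2$ against a fixed bounded function, and Fatou's lemma applies on the left.

Near $\zeta_j$ we have $w\le C|\zeta-\zeta_j|^{2-2d_j}|g|^2$ and $|\nabla\Phi|\le C|\zeta-\zeta_j|^{-1}$. By (\ref{vanish}), the right member of (\ref{green}) is therefore
\[
\re\int_\D\eta_\varepsilon h|g|^2dm+o(1).
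\]
Since $h$ vanishes to order at least $n$ at the origin, (\ref{moments}) gives $\int_\D h((1-\varepsilon)\zeta)|g|^2dm=0$. Furthermore,
\[
|\eta_\varepsilon(\zeta)h(\zeta)-h((1-\varepsilon)\zeta)|\le C\sum_j\frac\varepsilon{(\varepsilon+|\zeta-\zeta_j|)^{2d_j+1}}.
\]
The integral of this bound against $|g|^2$ tends to zero, by (\ref{vanish}) and summation over dyadic annuli.

Letting $\varepsilon\to0$ in (\ref{green}), we obtain $\Phi\Delta w=0$. As $\Phi>0$ almost everywhere, $\Delta w=0$. Being locally the squared modulus of an analytic function, $w$ is then constant. But $w(0)=0$, so $g\equiv0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:poly}
Let $f_0$ be a polynomial of degree $n$, and $f_t$ the regular solution. For every $t$, $g_t$ has at most $n-1$ zeros on $\partial\D$, counted with multiplicity. The $f_t$ are rational functions whose degrees are bounded for $0\le t<\infty$.
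\end{corollary}

\begin{proof}
For $k\ge n$ the function $\varphi_{0,t}^kg_0$ vanishes to order at least $n$ at the origin, so it is orthogonal to $g_0$ in $L^2(\D)$. By (\ref{qi}), $g_t$ satisfies (\ref{moments}), and Theorem~\ref{thm:count} gives the first assertion.

By Stokes' formula, (\ref{moments}) says that $\int_{\partial\D}\zeta^kf_t^*g_t\,d\zeta=0$ for $k\ge n$. Thus $\zeta^nf_t^*g_t$ extends analytically to $\D$. It follows that $f_t$ is rational (compare \cite[Section~9.2]{GL14}), of degree at most $n$ plus the number of zeros of $g_t$ in $\D$. That number is bounded, by Theorem~\ref{thm:main}(ii).
\end{proof}

\begin{remark}
The bound $n-1$ is attained if all zeros of $g_0$ lie on $\partial\D$. It concerns one transition at a time. The proof of Proposition~\ref{prop:finite} is by compactness and gives no bound for the total number of transitions. We leave open whether this number can be bounded in terms of $n$ alone.
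\end{remark}

\subsection{An extremal problem in the Bergman space}

Given $c_0\ne0$ and $c_1,\dots,c_{n-1}$, consider the problem of minimizing $\int_\D|g|^2dm$ among the zero-free analytic functions with these first $n$ Taylor coefficients. With $g=f'$, this asks for a locally univalent map of least area. Aharonov, B\'en\'eteau, Khavinson and Shapiro \cite{ABKS} proved that the extremal function exists and is bounded, and conjectured that its singular inner factor comes from finitely many point masses. Sheil-Small proved that its outer factor is a polynomial of degree at most $n-1$ \cite{SS11}, and treated the case of two coefficients in \cite{SS13}. Theorem~\ref{thm:count} determines the form of the singular factor for every $n$.

\begin{corollary}
The extremal function has the form
\[
g(\zeta)=Q(\zeta)\exp\Big(-\sum_{j=1}^{n-1}\lambda_j\frac{\zeta_j+\zeta}{\zeta_j-\zeta}\Big),
\]
where $\lambda_j\ge0$, $|\zeta_j|=1$, and $Q$ is a polynomial of degree at most $n-1$ without zeros in $\D$.
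\end{corollary}

\begin{proof}
For $k\ge n$ and $c\in\C$, the function $g\exp(c\zeta^k)$ is a competitor. Differentiation at $c=0$ gives (\ref{moments}). Since $g$ is bounded, it has radial limit zero almost everywhere with respect to its singular measure. At such a point the nontangential limit is also zero, by Lindel\"of's theorem. Together with boundedness this gives (\ref{vanish}) with $d_j=1$. So there are at most $n-1$ such points, and they carry the singular measure. The form of the outer factor is given by \cite{SS11}.
\end{proof}

\end{document}
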